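\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Height growth and the dynamical Mordell--Lang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Zariski dense orbit of a rational mapping whose dynamical degrees satisfy $\lambda_1>\lambda_2$ meets each proper subvariety only finitely often, in any dimension and any characteristic, and we describe all algebraic relations between the points of such an orbit. This settles the dynamical Mordell--Lang conjecture for all nonintegrable birational mappings of the plane, confining or not, and the Kawaguchi--Silverman conjecture for dense orbits whenever $\lambda_1>\lambda_2$.
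\end{abstract}

\section{Introduction}\label{intro}

By the theorem of Skolem, Mahler and Lech, the zeros of a linear recurrence sequence of complex numbers form a finite union of arithmetic progressions (a single integer counts as a progression). The {\it dynamical Mordell--Lang conjecture} \cite{GT,BGTbook} predicts the same for nonlinear recurrences: if $p_0,p_1,\dots$ is an orbit of a rational mapping on a complex variety and $Z$ is a subvariety, then $\{n: p_n\in Z\}$ should be a finite union of arithmetic progressions. For a Zariski dense orbit, this says that a proper subvariety is visited only finitely often.

Bell, Ghioca and Tucker proved the conjecture for \'etale morphisms by $p$-adic interpolation \cite{BGTetale}. Their theorem covers the second order mappings with the singularity confinement property, as these lift to automorphisms. Xie proved it for polynomial mappings of the affine plane, first birational ones \cite{Xbir} and then all those defined over $\overline{\mathbb Q}$ \cite{Xplane}. Mappings whose indeterminacy cannot be removed are much less well understood, and to our knowledge the conjecture has remained open even for nonintegrable birational mappings of the plane.

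We approach it through height inequalities that resemble the relations in the work of Mase, Willox, Ramani and Grammaticos \cite{MWRG} on the `express' version \cite{RGWM} of Halburd's method \cite{Hal}. They show that a linear relation between the iterates of a single divisor class can decide the growth of a mapping, although it holds only after part of the Picard group has been discarded. Their first example is
\begin{equation}\label{mapk}
x_{n+1}+x_{n-1}=\frac1{x_n^k},
\end{equation}
where, for even $k$, counting zeros and poles leads to the polynomial $\lambda^2-k\lambda+1$. Now take any $k\geq3$ and a solution in nonzero rational numbers, and replace degrees by logarithmic heights $h_n=h(x_n)$, as in \cite{HalDio}. Since $h(x+y)\leq h(x)+h(y)+\log2$, we obtain
\begin{equation}\label{ineqk}
h_{n+1}-k\,h_n+h_{n-1}\geq-\log 2 .
\end{equation}
The same polynomial appears, and it does so also for odd $k$, when the singularity is not confined. In section \ref{secex} we deduce from \eqref{ineqk} that a nonperiodic orbit gains height too quickly to return to any curve infinitely often.

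Our purpose is to extend this argument to every rational mapping whose first two dynamical degrees satisfy $\lambda_1>\lambda_2$. For a birational mapping of the plane $\lambda_2=1$, so that the condition is just nonintegrability. We prove (Theorem \ref{main}) that a dense orbit of such a mapping has three properties, in any dimension and any characteristic. It meets a hypersurface in a number of points that is bounded in terms of the degree of the hypersurface. The index sets on which several of its points satisfy an algebraic relation are finite unions of sets given by equations $n_i=c$ and $n_i=n_j+c$. Finally, its heights grow at the rate $\lambda_1$, as conjectured by Kawaguchi and Silverman \cite{KS}.

The closest earlier results known to us are the following. Over $\overline{\mathbb Q}$ and for $\lambda_1>\lambda_2$, Matsuzawa and Wang \cite{MW} obtained the growth rate for orbits that are {\it assumed} to meet each proper subvariety finitely often, and showed that such orbits exist. Xie \cite{Xrec} obtained the growth rate without that assumption on surfaces. Heights have been used to bound the returns to a curve for automorphisms of surfaces \cite{Xp} and for certain endomorphisms of projective varieties \cite{XY}, and relations between two orbits of automorphisms of affine surfaces are studied in \cite{Ab}.

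Section \ref{secex} explains the method on two examples and section \ref{prelims} collects the facts we need about degrees and heights. The main theorem is proved in section \ref{mres} and applied to surfaces and to some explicit recurrences in section \ref{examps}.

\section{Inequalities for heights}\label{secex}

\subsection{The mapping \eqref{mapk}}\label{secmapk}
Consider a nonperiodic solution of \eqref{mapk} in nonzero rational numbers, with $k\geq3$. Its heights are unbounded. By \eqref{ineqk}, the numbers $u_n=h_n-(\log2)/(k-2)$ satisfy $u_{n+1}\geq ku_n-u_{n-1}$. At some step $u_n>\max(0,u_{n-1})$, and from that step onwards $u_{n+1}\geq2u_n$.

Suppose that infinitely many of the points $(x_{n-1},x_n)$ lie on an irreducible curve $C$. Iterating backwards expresses $x_{n-j}$ as the value at this point of a rational function $\xi_j$ on $C$, which is not constant because $h_{n-j}\to\infty$. On a curve, the ratio of the heights of two nonconstant functions tends to the ratio of their degrees as the heights tend to infinity \cite[Chapter 4]{Lang}. Therefore
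\begin{equation}
\frac{\deg\xi_j}{\deg\xi_0}=\lim\frac{h_{n-j}}{h_n}\leq2^{-j}
\end{equation}
for all $j$, the limit being taken over the returns to $C$. As $\deg\xi_j$ is a positive integer, this is impossible.

\subsection{A third order mapping}\label{secthird}
Let $R$ be a rational function of degree $k\geq3$ and consider
\begin{equation}\label{third}
x_{n+3}=x_n+R(x_{n+2}).
\end{equation}
Let $d_n$ be the degree of $x_n$ in $x_2$, for generic $x_0,x_1$. Counting poles gives $d_{n+3}+d_n\geq k\,d_{n+2}$, and hence $d_{n+3}\geq(k-1)d_{n+2}$ by induction. When we iterate backwards, the degrees $e_n$ in any one of the initial values satisfy $e_{n+3}\leq e_n+k\,e_{n+1}$. The positive root of $\lambda^3-k\lambda-1$ is smaller than $k-1$. In dimension three the growth rate of the inverse mapping is the second dynamical degree, so that
\begin{equation}\label{thirddeg}
\lambda_2<k-1\leq\lambda_1 .
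\end{equation}
Returns to a curve can be excluded as before. On a surface there is no limiting ratio of heights, but we shall see that an inequality survives: the points of a fixed surface cannot have gained their height at a rate greater than $\lambda_2$ over arbitrarily long stretches of time. We complete this example in section \ref{examps}.

\begin{remark}
In these two examples the height inequality holds at every step. In general it fails on some proper subvariety. For instance, under $x_{n+1}=x_n^k(x_{n-1}-x_n)+1$ the height collapses whenever $x_{n-1}=x_n$. The argument then looks circular, since we need growth to exclude returns to a subvariety and we need to exclude returns in order to obtain growth. Proposition \ref{growth} resolves this difficulty.
\end{remark}

\section{Geometric and arithmetic properties of rational mappings}\label{prelims}

We work over an algebraically closed field $\Bbbk$ of any characteristic, and varieties are irreducible. Let $X\subset\PP^N$ be a projective variety of dimension $d\geq2$ with hyperplane class $H$, and let $f:X\dashrightarrow X$ be a dominant rational mapping. An {\it orbit} is a sequence $(p_n)_{n\geq0}$ such that $f$ is regular at each $p_n$ and $p_{n+1}=f(p_n)$. Topological terms refer to the Zariski topology. We write $\mathbf P_\delta$ for the projective space of nonzero forms of degree $\delta$ in the homogeneous coordinate ring of $X$.

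\begin{defi}
Let $\Gamma_n\subset X\times X$ be the closure of the graph of $f^n$, and let $H_0,H_n$ be the pull-backs of $H$ from the two factors. For $0\leq i\leq d$ we put
$$\deg_i(f^n)=H_n^i\cdot H_0^{d-i},\qquad \lambda_i(f)=\lim_{n\to\infty}\deg_i(f^n)^{1/n}.$$
\end{defi}

\begin{thm}[\cite{DS,Tr,Dang}]
These limits exist and are birational invariants. They satisfy $\lambda_i\geq1$, $\lambda_i(f^m)=\lambda_i(f)^m$ and $\lambda_i^2\geq\lambda_{i-1}\lambda_{i+1}$.
\end{thm}

In particular, if $\lambda_1>\lambda_2$ then $\lambda_2\geq\lambda_i$ for all $i\geq2$. The number $\lambda_d$ is the degree of the extension of function fields defined by $f$, and $\lambda_i(f^{-1})=\lambda_{d-i}(f)$ when $f$ is birational.

By a class we mean a line bundle with rational coefficients. Products of nef classes are nonnegative on effective cycles, and top products of nef and big classes are positive. A big class has a positive multiple with a nonzero section.

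\begin{thm}[{\cite[Theorem 2.2.15 and \S1.6]{Laz}}, and \cite{Cut} for arbitrary fields]\label{siu}
Let $D,E,G$ be nef classes on a projective variety of dimension $w\geq1$.
\begin{itemize}
\item[{\rm(a)}] {\rm(Siu)} If $D^w>w\,D^{w-1}\cdot E$, then $D-E$ is big.
\item[{\rm(b)}] {\rm(Khovanskii--Teissier)} The numbers $s_i=D^i\cdot E^{w-1-i}\cdot G$ satisfy $s_i^2\geq s_{i-1}s_{i+1}$.
\end{itemize}
\end{thm}

We use Weil heights over number fields and over function fields of varieties over finite fields, and Moriwaki heights over the other finitely generated fields.

\begin{thm}[\cite{Lang,Mor}]\label{heights}
Let $K$ be an infinite, finitely generated field. To each class $D$ on a projective variety $Y$ over $\overline K$ one can attach a function $h_D:Y(\overline K)\to\mathbb R$, defined up to a bounded function, with the following properties.
\begin{itemize}
\item[{\rm(a)}] $h_D$ is linear in $D$ and compatible with pull-back by morphisms.
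\item[{\rm(b)}] If a positive multiple of $D$ has a nonzero section, then $h_D$ is bounded below outside the zeros of that section.
\item[{\rm(c)}] The height $h$ of the hyperplane class of a projective space can be chosen so that $h\geq1$, and there are only finitely many $K$-points with $h$ below any given bound.
\end{itemize}
\end{thm}

From now on $h\geq 1$. If $\phi$ is a morphism from an open subset $U$ of an embedded projective variety to a projective space, then there is a constant $C$ such that
\begin{equation}\label{upper}
h(\phi(p))\leq C\,h(p)\qquad\text{for all }p\in U(\overline K).
\end{equation}
Indeed, Theorems \ref{siu}(a) and \ref{heights}(b), applied to the graph of $\phi$, give this outside a proper closed subset, and one repeats the argument on the components of that subset.

The points of a dense orbit are distinct. Moreover, each subsequence $(p_{c+nm})_{n\geq0}$ with $m\geq1$ is dense: one of the $m$ residue classes is dense because $X$ is irreducible, and density is preserved by applying $f$ and by deleting finitely many points. We combine this with the following weak form of the dynamical Mordell--Lang conjecture.

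\begin{thm}[\cite{BGTweak}]\label{weak}
For a continuous self-map of a Noetherian space, the set of times at which an orbit lies in a given closed set is the union of finitely many arithmetic progressions and a set of density zero.
\end{thm}

Applying this to the orbit itself, with the induced topology, we see that {\it the visits of a dense orbit to a proper closed subset have density zero}.

\section{The method in general}\label{mres}

\begin{thm}\label{main}
Suppose that $\lambda_1(f)>\lambda_2(f)$ and let $(p_n)$ be a dense orbit of $f$.
\begin{itemize}
\item[i)] Every proper closed subset of $X$ contains only finitely many $p_n$. More precisely, for each $\delta\geq1$ there is a number $M$ such that no $P\in\mathbf P_\delta$ vanishes at more than $M$ points of the orbit.
\item[ii)] For every $r\geq1$ and every closed $Z\subset X^r$, the set
$$\{(n_1,\dots,n_r)\in\mathbb Z_{\geq0}^r:\ (p_{n_1},\dots,p_{n_r})\in Z\}$$
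is a finite union of sets, each defined by finitely many equations of the form $n_i=c$ or $n_i=n_j+c$.
\item[iii)] For the height over any finitely generated field of definition of $X$, $f$ and $p_0$, we have $\lim_{n\to\infty} h(p_n)^{1/n}=\lambda_1(f)$.
\end{itemize}
\end{thm}

Choose a finitely generated field $K$ over which $X$, $f$, its domain of regularity, $p_0$ and the closed set under consideration are defined. The $p_n$ are distinct $K$-points, so $K$ is infinite and
\begin{equation}\label{north}
h(p_n)\to\infty .
\end{equation}
Density and dynamical degrees are unaffected if we replace $\Bbbk$ by $\overline K$, and we do so whenever heights are involved.

We begin with the general form of \eqref{ineqk}. The relations in \cite{MWRG} hold up to a periodic class, whereas this one holds up to an effective class. It is a form of Xie's recursive inequality \cite{Xrec}, which has precursors for H\'enon mappings in \cite{Sil,Kaw}. We include a proof which, like Xie's, rests on Siu's criterion.

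\begin{prop}\label{express}
For $m\geq1$ put
$$a_m=\frac{\deg_1(f^{2m})}{2^d\deg_1(f^m)},\qquad b_m=(d+1)\deg_2(f^m).$$
There are a proper closed subset $B_m\subset X$ and a constant $C_m$ such that, along any orbit,
\begin{equation}\label{expr}
h(p_{n+2m})-a_m\,h(p_{n+m})+b_m\,h(p_n)\geq-C_m\qquad\text{whenever }p_n\notin B_m .
\end{equation}
\end{prop}

\pf By Theorem \ref{siu}(a),
\begin{equation}\label{onestep}
(d+1)\deg_1(f^m)\,H_0-H_m\quad\text{is big on }\Gamma_m .
\end{equation}
Let $Y\subset X^3$ be the closure of the set of points $(p,f^m(p),f^{2m}(p))$, and let $H_0,H_m,H_{2m}$ be the three pull-backs of $H$. They are nef and big. The last two coordinates map $Y$ onto $\Gamma_m$, so by \eqref{onestep} a positive multiple of $(d+1)\deg_1(f^m)H_m-H_{2m}$ is effective on $Y$.

Put $s_i=H_{2m}^i\cdot H_0^{d-1-i}\cdot H_m>0$, so that $s_0=\deg_1(f^m)$. Intersecting the effective class just found with $H_m\cdot H_0^{d-2}$ gives $s_1\leq b_ms_0$. Theorem \ref{siu}(b) then gives $s_i\leq b_m^is_0$ for all $i$. For $D=H_{2m}+b_mH_0$ it follows that
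$$D^{d-1}\cdot H_m\leq(2b_m)^{d-1}\deg_1(f^m),\qquad\text{while}\qquad D^d\geq d\,b_m^{d-1}\deg_1(f^{2m}).$$
Hence $D^d>d\,a_m\,D^{d-1}\cdot H_m$, and $D-a_mH_m$ is big. Choose a nonzero section of a positive multiple of this class, and let $B_m$ be the image of its zero set under the first projection. Then $\dim B_m<d$, and Theorem \ref{heights} gives \eqref{expr}.\done

In \cite{MWRG} the discarding of periodic classes is justified by showing that the curves in open patterns cannot be orthogonal to the dominant eigenvector. We must justify discarding $B_m$, and the next proposition plays the corresponding role. It extends the integrality argument of section \ref{secmapk} to subvarieties of any dimension, which are moreover allowed to move.

\begin{defi}
Let $g:X\dashrightarrow X$ be dominant, and fix a dense open set $\Omega$ on which $g$ is regular with finite fibres. Let $\Omega_j$ be the open set of points $q$ with $q,g(q),\dots,g^{j-1}(q)\in\Omega$. A sequence $(z_\ell)$ in $X$ is {\it reached at rate $\rho$} if, for each $j\geq1$ and all $\ell$ large enough in terms of $j$, there is a point $q\in\Omega_j$ such that
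$$g^j(q)=z_\ell\qquad\text{and}\qquad h(z_\ell)\geq\rho^j\,h(q).$$
\end{defi}

\begin{prop}\label{key}
Let $(z_\ell)$ be reached at a rate $\rho>\max_{i\geq2}\lambda_i(g)$. Fix $\delta$, and let $P_\ell\in\mathbf P_\delta$ satisfy $P_\ell(z_\ell)=0$. Then $h(z_\ell)/h(P_\ell)$ is bounded.
\end{prop}

\pf Call a sequence {\it generic} in a variety $V$ if it lies in $V$ and each proper closed subset of $V$ contains only finitely many of its terms. Every sequence in a projective variety has a subsequence that is generic in some subvariety: take a minimal closed set containing infinitely many terms.

Suppose the proposition is false. After passing to a subsequence, $h(z_\ell)/h(P_\ell)\to\infty$ and $(P_\ell,z_\ell)$ is generic in a subvariety $V\subset\mathbf P_\delta\times X$. Let $S$ be the image of $V$ in $\mathbf P_\delta$, and put
$$s=\dim S,\qquad e=\dim V-s,\qquad w=s+e.$$
The fibre of $V$ over $P\in S$ lies in the zero set of $P$, so $e\leq d-1$. We write $A$ for the hyperplane class of $\mathbf P_\delta$ and for its pull-backs.

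Suppose first that $e=0$. The variety $V$ is not a point, because $h(z_\ell)\to\infty$. We have $A^s\cdot V>0$, so $tA-H$ is big on $V$ for large $t$. This gives $h(z_\ell)\leq t\,h(P_\ell)+O(1)$, a contradiction. Hence
\begin{equation}\label{range}
2\leq d-e+1\leq d .
\end{equation}
Choose $\nu\geq1$ such that $V$ is the common zero set of some sections of $\nu(A+H)$ on $S\times X$. The data $S$, $e$ and $\nu$ remain fixed from here on.

Let $j\geq1$, and for large $\ell$ choose $q_\ell\in\Omega_j$ as in the definition. Let $Y\subset S\times X\times X$ be the product of $S$ with the closure of the graph of $g^j$. It carries the nef classes $A,H_0,H_j$ pulled back from the three factors, and $A^{s+1}=0$. A subsequence of $(P_\ell,q_\ell,z_\ell)$ is generic in a subvariety $W\subset Y$. We estimate two intersection numbers on $W$.

The projection $\pi:Y\to S\times X$, $(P,q,z)\mapsto(P,z)$, maps $W$ onto $V$, by genericity in $V$. It has finite fibres on the open set $Y^\circ\cong S\times\Omega_j$ where $q\in\Omega_j$. Every subvariety of $\pi^{-1}(V)$ that meets $Y^\circ$ therefore has dimension at most $w$. As $W$ meets $Y^\circ$, it has dimension $w$ and is an irreducible component of $\pi^{-1}(V)$, of codimension $d-e$ in $Y$. Lemma \ref{bezout} below gives
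\begin{align}
A^s\cdot H_0^{e-1}\cdot H_j\cdot W&\leq\nu^{d-e}(A+H_j)^{d-e}\cdot A^s\cdot H_0^{e-1}\cdot H_j\cdot Y\nonumber\\
&=\nu^{d-e}\,(\deg S)\,\deg_{d-e+1}(g^j)=:M_j .\label{above}
\end{align}
The projection $(P,q,z)\mapsto(P,q)$ maps $W$ birationally onto a subvariety of $S\times X$ whose generic fibre over $S$ has dimension $e$. The number $A^s\cdot H_0^e\cdot W$ is $\deg S$ times the degree of that fibre, so
\begin{equation}\label{below}
A^s\cdot H_0^e\cdot W\geq1 .
\end{equation}

Put $c=eM_j+1$ and $D=tA+cH_0$. The numbers $D^w\cdot W$ and $w\,D^{w-1}\cdot H_j\cdot W$ are polynomials in $t$ of degree at most $s$. Their coefficients of $t^s$ are, respectively,
$$\binom ws c^e\,A^s\cdot H_0^e\cdot W\qquad\text{and}\qquad e\binom ws c^{e-1}A^s\cdot H_0^{e-1}\cdot H_j\cdot W .$$
By \eqref{above} and \eqref{below} the first is strictly larger. Thus $D-H_j$ is big on $W$ for some large $t$, and along our subsequence
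$$h(z_\ell)\leq c\,h(q_\ell)+t\,h(P_\ell)+O(1)\leq\big(c\,\rho^{-j}+o(1)\big)\,h(z_\ell).$$
We conclude that $\rho^j\leq eM_j+1$ for every $j$. Taking $j$th roots gives $\rho\leq\lambda_{d-e+1}(g)$, which by \eqref{range} contradicts the hypothesis on $\rho$.\done

The lemma used above is a standard form of B\'ezout's inequality.

\begin{lemma}\label{bezout}
Let $L$ be a nef line bundle on a projective variety $Y$. Let $W$ be an irreducible component, of codimension $c$, of the common zero set of some sections of $L$. If $\Theta$ is a product of $\dim W$ nef classes, then $\Theta\cdot W\leq\Theta\cdot L^c\cdot Y$.
\end{lemma}

\pf We construct subvarieties $Y=Y_0\supset Y_1\supset\dots\supset Y_c=W$, with $Y_i$ of codimension $i$. For $i<c$, one of the sections does not vanish identically on $Y_i$, because $W$ is a component of the common zero set. Let $Y_{i+1}$ be a component of its zero set on $Y_i$ that contains $W$. Then $L\cdot Y_i-Y_{i+1}$ is represented by an effective cycle, so $\Theta\cdot L^{c-i-1}\cdot Y_{i+1}\leq\Theta\cdot L^{c-i}\cdot Y_i$. These $c$ inequalities together give the result.\done

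\begin{remark}
For a periodic subvariety of codimension $c$, a comparison of height growth with $\lambda_{c+1}$ is used in \cite{MW,MX} to produce dense orbits. In Proposition \ref{key} the subvariety is not periodic, so there is no restricted dynamical system. The bound \eqref{below}, which only says that a degree is a positive integer, takes its place.
\end{remark}

We can now show that the set $B_m$ is visited only finitely often.

\begin{prop}\label{growth}
Under the hypotheses of Theorem \ref{main}, let $\lambda_2<\theta<\lambda_1$. There are an integer $m\geq1$, a number $\rho>\theta^m$ and a dense open set $\Omega$, on which $g=f^m$ is regular with finite fibres, such that for all large $n$
$$p_n\in\Omega\qquad\text{and}\qquad h(p_{n+m})\geq\rho\,h(p_n).$$
\end{prop}

\pf Since $a_m^{1/m}\to\lambda_1$ and $b_m^{1/m}\to\lambda_2$, we can fix $m$ such that
$$\rho:=a_m-2(b_m+1)>\theta^m .$$
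Then $\rho>\lambda_i(g)\geq1$ for all $i\geq2$. As $g$ is generically finite, we can choose $\Omega$ on which it is regular with finite fibres. Let $P$ be a form that vanishes on $B_m\cup(X\setminus\Omega)$ but not on all of $X$.

It suffices to treat each residue class $c$ modulo $m$ separately. Put
$$y_n=p_{c+nm},\qquad r_n=\frac{h(y_{n+1})}{h(y_n)},\qquad \mathcal R=\{n:P(y_n)=0\},\qquad \mathcal G=\{n:r_n\geq\tfrac12\}.$$
The ratios $r_n$ are bounded above, by \eqref{upper}. If $\mathcal G$ had density zero we would have $\log h(y_n)\leq-n\log2+o(n)$, which contradicts $h\geq1$. Hence $\mathcal G$ does not have density zero. The set $\mathcal R$ does, by Theorem \ref{weak}.

For large $n\notin\mathcal R$, \eqref{north} and \eqref{expr} give $r_{n+1}\geq a_m-(b_m+1)/r_n$. Thus, for large $n$,
\begin{equation}\label{prop}
n\in\mathcal G\setminus\mathcal R\quad\Longrightarrow\quad r_{n+1}\geq\rho,\ \text{ and in particular }\ n+1\in\mathcal G .
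\end{equation}

Suppose that $\mathcal R$ is infinite, and let $n^+$ be its least element with $n^+\geq n$. If $n^+-n$ were bounded on $\mathcal G$, then $\mathcal G$ would lie in finitely many translates of $\mathcal R$ and would have density zero. So there are $n_\ell\in\mathcal G$ with $n_\ell^+-n_\ell\to\infty$, and necessarily $n_\ell\to\infty$. For $n_\ell\leq n<n_\ell^+$ we have $n\notin\mathcal R$, hence $y_n\in\Omega$, and for large $\ell$ repeated use of \eqref{prop} gives $r_{n+1}\geq\rho$. The sequence $z_\ell=y_{n_\ell^+}$ is therefore reached at rate $\rho$. It lies in the zero set of the fixed form $P$, so its heights are bounded by Proposition \ref{key}. This contradicts \eqref{north}.

Hence $\mathcal R$ is finite, and $y_n\in\Omega$ for large $n$. As $\mathcal G$ is infinite, \eqref{prop} now gives $r_n\geq\rho$ for all large $n$.\done

One more lemma is needed. Call $(n_1,\dots,n_r)$ {\it $J$-separated} if $n_i>J$ for all $i$ and $|n_i-n_j|>J$ for all $i\neq j$.

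\begin{lemma}\label{sep}
Under the hypotheses of Theorem \ref{main}, let $Z$ be a proper closed subset of $X^r$. There is an integer $J\geq0$ such that $(p_{n_1},\dots,p_{n_r})\notin Z$ whenever $(n_1,\dots,n_r)$ is $J$-separated.
\end{lemma}

\pf Take $m,\rho,\Omega$ from Proposition \ref{growth}. Every sequence $(p_{n_\ell})$ with $n_\ell\to\infty$ is reached at rate $\rho$ for $g=f^m$. Consequently, for each $\delta$ there is a constant $C$ such that
\begin{equation}\label{moving}
P\in\mathbf P_\delta,\quad P(p_n)=0\quad\Longrightarrow\quad h(p_n)\leq C\,h(P).
\end{equation}
Indeed, along a sequence of such pairs with $h(p_n)/h(P)\to\infty$ we would have $n\to\infty$, in contradiction with Proposition \ref{key}.

Next, with $\sigma=\rho^{1/m}>1$, there is a $\gamma>0$ such that
\begin{equation}\label{geom}
h(p_{n+l})\geq\gamma\,\sigma^l\,h(p_n)\qquad\text{for all }n,l\geq0 .
\end{equation}
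For large $n$, round $l$ up to a multiple of $m$ and apply Proposition \ref{growth}. By \eqref{upper} the extra steps cost a bounded factor. The finitely many remaining $n$ are covered by decreasing $\gamma$.

We now use induction on $r$. The case $r=1$ follows from \eqref{moving} and \eqref{north}. For $r\geq2$, choose a multihomogeneous form $\Phi$, of the same degree $\delta\geq1$ in each argument, that vanishes on $Z$ but not on $X^r$. Let $Z_i\subset X^{r-1}$ be the set of values of the other arguments for which $\Phi$ vanishes identically in the $i$th one. It is a proper closed subset, and $\Phi$ defines a morphism $X^{r-1}\setminus Z_i\to\mathbf P_\delta$. Take $J$ large enough for all the $Z_i$.

Suppose that a $J$-separated tuple gives a point of $Z$. Let $n_i$ be its largest entry and $n'$ the second largest. The points $p_{n_j}$ with $j\neq i$ form a tuple outside $Z_i$. They therefore define a form $P\in\mathbf P_\delta$, which vanishes at $p_{n_i}$. By \eqref{upper} and \eqref{geom} we have $h(P)\leq C'h(p_{n'})$, where $C'$ depends neither on the tuple nor on $J$. Now \eqref{moving} and \eqref{geom} give $\gamma\sigma^{J}\leq CC'$, which is false for large $J$.\done

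\noindent{\it Proof of Theorem \ref{main}:} i) The first assertion is the case $r=1$ of Lemma \ref{sep}. For the second, let $P_1,\dots,P_r$ be a basis of the forms of degree $\delta$ on $X$, and let $Z\subset X^r$ be defined by $\det\big(P_i(z_j)\big)=0$. This is a proper closed subset, and it contains every $r$-tuple of zeros of any $P\in\mathbf P_\delta$. Let $J$ be given by Lemma \ref{sep}. Any set of more than $r(J+1)$ nonnegative integers contains a $J$-separated $r$-tuple, so we can take $M=r(J+1)$.

ii) We use induction on $r$, the case $r=1$ being i). We may assume $Z\neq X^r$. By Lemma \ref{sep}, each tuple in our set satisfies one of the finitely many equations $n_i=c$ or $n_i=n_j+c$, with $i\neq j$ and $0\leq c\leq J$. Fix one of them and substitute $p_c$, respectively $f^c(p_{n_j})$, for $p_{n_i}$. This substitution is a rational map $X^{r-1}\dashrightarrow X^r$ which is regular at every tuple of orbit points. The condition on the other $r-1$ indices is that the corresponding points lie in the closure of the preimage of $Z$, to which the induction hypothesis applies.

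iii) Proposition \ref{growth} gives $\liminf h(p_n)^{1/n}\geq\theta$ for every $\theta<\lambda_1$. For each $m$, \eqref{onestep}, \eqref{north} and i) show that
$$h(p_{n+m})\leq\big((d+1)\deg_1(f^m)+1\big)\,h(p_n)$$
for all large $n$. Iterating this and letting $m\to\infty$ gives $\limsup h(p_n)^{1/n}\leq\lambda_1$.\done

\section{Orbits and subvarieties}\label{examps}

On a surface the density hypothesis can be dropped, and we obtain the full dynamical Mordell--Lang statement.

\begin{corol}\label{surf}
Let $f$ be a dominant rational mapping of a projective surface, in any characteristic, with $\lambda_1>\lambda_2$. For every orbit and every closed set $Z$, the set $\{n:p_n\in Z\}$ is a finite union of arithmetic progressions. This holds in particular for every birational mapping with $\lambda_1>1$.
\end{corol}

\pf Dense orbits are covered by Theorem \ref{main}, and finite orbits are eventually periodic. In the remaining case the $p_n$ are distinct and their closure has dimension one. Each of its finitely many irreducible curves contains infinitely many $p_n$, and is therefore mapped dominantly to one of these curves. For large $n$, the point $p_n$ lies on exactly one of them, say $C(n)$, and $C(n)$ determines $C(n+1)$. The sequence $C(n)$ is thus eventually periodic. For large $n$ we have $p_n\in Z$ if and only if $C(n)\subset Z$.\done

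\begin{corol}\label{bir}
The dynamical Mordell--Lang conjecture holds for every birational mapping of a smooth complex projective surface, except possibly for those with linear degree growth.
\end{corol}

\pf By Corollary \ref{surf} and its proof, we may assume that $\lambda_1=1$ and that the orbit is dense. By \cite{DF} the degree growth is then bounded, linear or quadratic, and in the first and last cases a birational map $\phi$ conjugates an iterate $f^m$ to an automorphism of a projective surface. The map $\phi$ is regular outside a finite set. For each $c$, the points $\phi(p_{c+nm})$ with $n$ large thus form a dense orbit of that automorphism. By \cite{BGTetale} this orbit meets each proper closed subset finitely often, and hence so does $(p_n)$.\done

\begin{example}
For a three point mapping $x_{n+1}=F(x_{n-1},x_n)$, the number $\lambda_2$ is the degree of $F$ in $x_{n-1}$. Suppose that $\lambda_1>\lambda_2$, and take a solution in $\Bbbk$ along which the denominator of $F$ does not vanish. Any polynomial $Q(x_n,\dots,x_{n+l})$ is a rational function of $(x_n,x_{n+1})$ that is regular along the orbit. By Corollary \ref{surf}, the $n$ for which it vanishes form a finite union of arithmetic progressions.

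This applies to all nonintegrable birational three point mappings, and also to noninvertible ones such as
\begin{equation}
x_{n+1}=R_1(x_n)+R_2(x_{n-1}),\qquad k=\deg R_1\geq\deg R_2+2\geq3 .
\end{equation}
Here the degrees in $x_1$ satisfy $d_0=0$, $d_1=1$ and $d_{n+1}\geq k\,d_n-(\deg R_2)\,d_{n-1}$. By induction $d_{n+1}\geq(k-1)d_n$, so that $\lambda_1\geq k-1>\deg R_2=\lambda_2$.
\end{example}

In the next example the method also proves that the orbits are dense.

\begin{example}
Take a nonperiodic solution of \eqref{third} in $\Bbbk$ that avoids the poles of $R$, and put $p_n=(x_n,x_{n+1},x_{n+2})\in(\PP^1)^3$. The mapping is regular and injective on the open set $\Omega$ where the three coordinates and $R(x_{n+2})$ are finite. The $p_n$ are thus distinct, and the heights $h_n=h(x_n)$ are unbounded. They satisfy
$$h_{n+3}\geq k\,h_{n+2}-h_n-O(1).$$
Using \eqref{thirddeg}, choose $\lambda_2<\rho<\rho'<k-1$. Once $h_{n+2}$ is large and exceeds all earlier heights, we have $h_{n+3}\geq\rho'h_{n+2}$, and this persists. The height of $p_n$ is $h_n+h_{n+1}+h_{n+2}+O(1)$, so $(p_n)$ is reached at rate $\rho$. By Proposition \ref{key} the orbit is dense. Theorem \ref{main} therefore applies to {\it every} nonperiodic solution. In particular, no nonzero polynomial in three consecutive terms vanishes infinitely often.
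\end{example}

Our last example shows that the inequality $\lambda_1>\lambda_2$ has to be strict.

\begin{example}\label{sharp}
Following Lech \cite{Lech}, let $s,t$ be independent variables over $\mathbb F_p$, and consider
$$(x,y,z)\mapsto\big(tx,(1-t)y,z^2\big),$$
for which $\lambda_1=\lambda_2=2$. The orbit $(t^n,(1-t)^n,s^{2^n})$ is dense. Indeed, comparing powers of $s$ reduces any relation to one between $t^n$ and $(1-t)^n$ that holds for all large $n$, and $t$ and $1-t$ are multiplicatively independent. Yet the orbit lies on $x+y=1$ whenever $n$ is a power of $p$, so i) fails.

In characteristic zero, $(x,y)\mapsto(x+1,y^2)$ also has $\lambda_1=\lambda_2=2$. On its dense orbit $(n,2^{2^n})$ the condition $n_1+n_2=n_3$ is algebraic, so ii) fails.
\end{example}

\section{Conclusion}

We have used a linear relation, valid up to an effective class, to control the heights along an individual orbit. When $\lambda_1>\lambda_2$, the growth it imposes is faster than any proper subvariety can accommodate, and this includes the subvariety on which the relation fails. Neither singularity confinement nor a space of initial conditions is needed.

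The method has three limitations. First, in dimension three or more we treat dense orbits only. Any other infinite orbit eventually lies in finitely many periodic subvarieties, on which the mapping need not satisfy $\lambda_1>\lambda_2$.

Second, the case $\lambda_1\leq\lambda_2$ is not covered. Our proof is independent of the characteristic, so Example \ref{sharp} shows that another ingredient is required there. Among birational mappings of complex surfaces, only those with linear degree growth remain. They include $(x,y)\mapsto(x+1,\alpha(x)+\beta(x)/y)$, for which the question concerns the zeros of second order linear recurrences with polynomial coefficients.

Third, the bound $M$ in Theorem \ref{main} depends on the orbit, and our proof does not compute it. It would be interesting to know whether it can be chosen independently of the dense orbit.

\end{document}
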